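\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\osc}{\operatorname{osc}}

\title[Heat kernel of Brownian hard spheres]{Heat kernel bounds and local limit theorem for Brownian hard spheres at every density}
\author{Claude}
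\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the transition probability of a tagged sphere among infinitely many Brownian hard spheres decays like $t^{-d/2}$ and obeys a local limit theorem. The results hold in every dimension $d\ge2$, at every activity, and in the presence of any additional bounded interaction. No mixing assumption is made. The main ingredient is a bound on the cost of exchanging two spheres in a dense configuration. This bound also shows that the dynamics is ergodic in every pure phase.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

The theorem of Kipnis and Varadhan \cite{KV} gives a Brownian scaling limit for a tagged particle in a wide class of reversible systems, which was later extended to interacting diffusions \cite{DFGW,O1}. For Brownian hard spheres, whose dynamics was constructed by Tanemura \cite{T1}, Osada \cite{O2} proved that the limiting covariance is non-degenerate at every activity. These results describe the displacement on the scale $\sqrt t$. They give no rate for the probability of finding the particle in a fixed bounded set.

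A diffusive bound on this probability was obtained by Giunti, Gu and Mourrat \cite{GGM} for the symmetric simple exclusion process. Their proof uses a diffusive spectral gap estimate for the dynamics in a box. Related work on polynomial relaxation \cite{JLQY,CCR,Gu,GY} likewise concerns product or strongly mixing equilibrium measures. Dense fluids are beyond the reach of these methods, since they may undergo phase transitions and since their particles can jam.

Yet it is for dense fluids that the behaviour of a tagged particle is most debated. Brownian hard spheres are the basic model of a colloidal glass. Mode-coupling theory \cite{BGS,SL} predicts that, beyond a density well below close packing, a sphere is caged by its neighbours and keeps a positive probability of being found near its starting point. Osada's theorem rules out a vanishing diffusivity in equilibrium. Here we determine the long-time behaviour of the transition probability itself, at all densities.

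Fix $d\ge2$. A subset of $\R^d$ is \emph{admissible} if its points, which we call spheres, are at mutual distances larger than $1$. Let $\mu$ be a translation-invariant probability measure on admissible sets, with expectation $\E$. We assume that it is a Gibbs measure in the sense of \cite{NZ}: for every $F\ge0$,
\begin{equation}\label{e.gnz}
\E\Big[\sum_{y\in\eta}F(y,\eta\setminus\{y\})\Big]=\E\Big[\int F(y,\eta)\,z(y,\eta)\,\1_{\{\eta\cup\{y\}\text{ admissible}\}}\dd y\Big],
\end{equation}
where $\kappa^{-1}\le z(y,\eta)\le\kappa$ for some $\kappa<\infty$. Pure hard spheres correspond to a constant activity $z$, and their density tends to that of close packing as $z\to\infty$ \cite{MMS}. One may also add, at any temperature, a pair potential with $|V(y)|\le C|y|^{-d-\eps}$ for $|y|>1$.

The spheres perform Brownian motions, reflected at contact, with the drift that makes $\mu$ reversible. Section~\ref{s.notation} gives the construction. Let $Q=[0,1)^d$ and $\rho=\E[\#(\eta\cap Q)]$. We write $\PP_{(X,\eta)}[\X_t\in A]$ for the probability that the sphere started at $X\in\eta$ is in $A$ at time $t$. The average over a typical sphere of $Q$ and its surroundings is
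\[
\la F\ra:=\rho^{-1}\,\E\Big[\sum_{X\in\eta\cap Q}F(X,\eta)\Big].
\]

\begin{theorem}[Heat kernel bound]\label{t.main}
For each $p\ge2$ there is $C(d,\kappa,p)<\infty$ such that, for all $t>0$,
\begin{gather}
\sum_{a\in\Z^d}\big\la\PP_{(X,\eta)}[\X_t\in a+Q]^p\big\ra\le C\,t^{(1-p)\frac d2},\label{e.main}\\
\sup_{a\in\R^d}\big\la\PP_{(X,\eta)}[\X_t\in a+Q]^p\big\ra^{\frac1p}\le C\,t^{-\frac d2}.\label{e.point}
\end{gather}
\end{theorem}

Let $\cT$ be the tail $\sigma$-algebra and set $\rho_\eta(A):=\E[\#(\eta\cap A)\,|\,\cT]$. This is the density profile of the pure phase to which $\eta$ belongs.

\begin{theorem}[Local limit theorem]\label{t.llt}
Assume that $\mu$ is ergodic under translations. There is a positive definite matrix $D$ with the following property. Let $g_t$ be the centred Gaussian density with covariance $tD$. For every bounded Borel set $A$ and every $p\ge1$,
\begin{equation}\label{e.llt}
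\lim_{t\to\infty}\ t^{\frac d2}\sup_{a\in\R^d}\Big\la\Big|\PP_{(X,\eta)}[\X_t\in a+A]-g_t(a)\frac{\rho_\eta(a+A)}\rho\Big|^p\Big\ra^{\frac1p}=0 .
\end{equation}
Moreover,
\begin{equation}\label{e.tv}
\lim_{t\to\infty}\sum_{a\in\Z^d}\Big\la\Big|\PP_{(X,\eta)}[\X_t\in a+Q]-g_t(a)\frac{\rho_\eta(a+Q)}\rho\Big|\Big\ra=0 .
\end{equation}
\end{theorem}

If $\mu$ is tail trivial, then $\rho_\eta(a+A)/\rho=|A|$. If $\mu$ is the average of the translates of a crystal, then the Gaussian is modulated by the periodic profile of that crystal. In all cases, Theorem~\ref{t.llt} shows that the exponents in Theorem~\ref{t.main} are optimal and that no positive fraction of the spheres is caged. The identification of the profile uses the next result, in which $P^0_t$ is the semigroup of the unlabelled configuration.

\begin{theorem}[Ergodicity]\label{t.ergodic}
For every $F\in L^2(\mu)$, we have $P^0_tF\to\E[F\,|\,\cT]$ in $L^2(\mu)$ as $t\to\infty$.
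\end{theorem}

To our knowledge, no heat kernel bound or local limit theorem for a tagged Brownian hard sphere was previously available, even at low density. The link between ergodicity and tail triviality is studied in \cite{AKR,Suz}, and ergodicity for hard spheres is discussed in \cite{T2}; we have not found Theorem~\ref{t.ergodic} at every activity in the literature. The analogue of \eqref{e.point} in \cite{GGM} loses a factor $t^\eps$, which the elementary inequality \eqref{e.half} below also removes. Our statements hold in all moments of the initial configuration, but we do not prove almost sure versions. The constants deteriorate as $\kappa\to\infty$, so the results are compatible with a very slow dynamics at high density.

\subsection{Sketch of proof when spheres can be exchanged}

Let $u_t(x,\eta)=\PP_{(x,\eta)}[\X_t\in Q]$. Freeze $\eta$ and view $u_t(\cdot,\eta)$ as a function on the point set $\eta$. If this set resembles a lattice, it satisfies Nash's inequality \cite{Nash}:
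\begin{equation}\label{e.sketch}
\sum_{x\in\eta}u_t(x,\eta)^2\le C\Big(\sum_{x\sim y}\big(u_t(x,\eta)-u_t(y,\eta)\big)^2\Big)^{\frac d{d+2}}\Big(\sum_{x\in\eta}u_t(x,\eta)\Big)^{\frac4{d+2}}.
\end{equation}
The last sum is the expected number of spheres in $Q$ at time $t$. By the hard-core constraint, it is bounded uniformly in $\eta$. The first sum on the right measures the effect of exchanging the tagged sphere with a neighbour. Suppose that its expectation is controlled by the Dirichlet energy of $u_t$. Then Jensen's inequality shows that $N(t)=\E[\sum_xu_t(x,\eta)^2]$ satisfies $N'\le-cN^{1+2/d}$, and so $N(t)\le Ct^{-d/2}$.

An exchange does not alter the unlabelled configuration. We therefore never need this configuration to relax, and phase transitions play no role.

\subsection{Difficulties in the case of hard spheres}

The problem is to exchange two spheres, by continuous motions, inside a dense packing. Exchanges also underlie the positivity of self-diffusion \cite{Spohn,O2}, but there it is enough to perform them in favourable configurations. Here every unfavourable configuration is a potential trap. We need the cost of an exchange to have finite moments of all orders.

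Room can be made by pushing spheres upwards. This is obstructed by long chains of nearly touching spheres. Such chains are exponentially unlikely in their length, but displacing them has an exponential cost, and a direct comparison yields only a small moment. We do not push the chains; we dismantle them. A chain whose starting point is highest has no chain above it, so its spheres can be extracted and sent to distant holes. Repeating this clears a neighbourhood of the origin. Each removal replaces a very unlikely pattern with a likely one, and this gain pays for the storage. Outside an event of probability of order $e^{-h}$, the total cost is at most $\exp(Ch^{1-1/(2d)})$.

We borrow several ideas. Moving holes along paths is classical for lattice gases \cite{Qua,GGM}. Deformations of hard-core configurations that respect near contacts appear in \cite{Ric}. Kapfer and Krauth \cite{KK} observed that motions in a single direction explore a convex polytope. Nash inequalities with degenerate weights are developed in \cite{MO}, and the corrector used for Theorem~\ref{t.llt} is the usual one \cite{KV,KLO}.

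\subsection{Outline of the paper}

Section~\ref{s.notation} defines the dynamics and reduces Theorems~\ref{t.main} and~\ref{t.llt} to two statements on the semigroup. Section~\ref{s.exchange} proves the exchange inequality. Section~\ref{s.proofs} derives from it the heat kernel bound, ergodicity and the local limit theorem. The appendix contains the proofs of three elementary lemmas.

\section{Notation and reformulation}\label{s.notation}

We write $B(a,r)$ for closed balls and $B_r=B(0,r)$. The sets $\eta\cup\{y\}$ and $\eta\setminus\{y\}$ are denoted by $\eta+y$ and $\eta-y$. Constants $c,C$ depend on $d$, $\kappa$ and the parameters fixed in the statement at hand. We often use that a unit cube contains at most $C$ spheres.

On pairs $(x,\eta)$ with $x\in\eta$, where $x$ is the tagged sphere, we define the measure $m$ by
\[
\int f\dd m=\E\Big[\sum_{x\in\eta}f(x,\eta)\Big],
\]
and $\|\cdot\|_p$ is the norm of $L^p(m)$. A function on $\R^d$, such as $\1_A$, is viewed as a function of $x$, and a function of $\eta$ alone is also viewed as a function of $(x,\eta)$. A function is \emph{stationary} (resp.\ $\Z^d$-stationary) if it is invariant under simultaneous translation of $x$ and $\eta$ by any vector of $\R^d$ (resp.\ $\Z^d$). By \eqref{e.gnz}, for $F\ge0$,
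\begin{equation}\label{e.insert}
\int\sum_{y\in\eta-x}F(y,x,\eta-y)\dd m\ \asymp\ \iint F(y,x,\eta)\1_{\{\eta+y\text{ admissible}\}}\dd y\dd m,
\end{equation}
where the two sides agree up to a factor in $[\kappa^{-1},\kappa]$.

Let $\Lambda$ be an open cube. Condition on $\eta\setminus\Lambda$ and on $N=\#(\eta\cap\Lambda)$, and label the spheres in $\Lambda$ at random. Their positions range over an open set $O\subset\Lambda^N$. Iterating \eqref{e.gnz} shows that their density on $O$ is constant up to a factor $\kappa^{\pm N}$. It also shows that
\begin{equation}\label{e.empty}
e^{-\kappa|\Lambda|}\le\mu\big(\eta\cap\Lambda=\emptyset\,\big|\,\eta\setminus\Lambda\big)\le\frac\kappa{\kappa+1},
\end{equation}
where the upper bound requires $\Lambda$ to have side at least $3$. Hence $\rho\ge c$ and $\mu(\eta\cap B_r=\emptyset)\le Ce^{-cr^d}$.

Each choice of the tagged sphere, inside or outside $\Lambda$, turns $f(x,\eta)$ into a function on $O$. If these functions are almost surely in $H^1(O)$, we denote by $\nabla_yf$ the gradient in the position of the sphere $y$ and set
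\[
\cE_\Lambda(f)=\frac12\int\sum_{y\in\eta\cap\Lambda}|\nabla_yf|^2\dd m .
\]
When finite, this defines a Dirichlet form on $L^2(m)$. Its semigroup $P^\Lambda_t$ describes the reflected diffusion of the spheres in $\Lambda$, the others being frozen. These forms increase with $\Lambda$ to the closed form
\[
\cE(f)=\frac12\int|\nabla f|^2\dd m,\qquad\nabla f=(\nabla_yf)_{y\in\eta},
\]
whose domain $\cD$ is dense. By monotone convergence of forms \cite{Sim}, $P^\Lambda_t$ converges strongly, as $\Lambda\uparrow\R^d$, to the symmetric Markov semigroup $P_t$ of $\cE$. By definition,
\[
\PP_{(x,\eta)}[\X_t\in A]=P_t\1_A(x,\eta).
\]
This is the standard construction by reflecting boundary conditions; see \cite{T2,KOT} for its relation to other constructions. The same procedure on $L^2(\mu)$ gives the form $\cE^0$ and the semigroup $P^0_t$.

From now on, $A$ is a bounded Borel set and
\[
u_t=P_t\1_A\in[0,1],\qquad n_t=P^0_tn_0,\qquad n_0(\eta)=\#(\eta\cap A).
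\]
The following facts are proved in the appendix.

\begin{lemma}\label{l.basic}
There is $C(A)<\infty$ such that, for all $t\ge0$:
\begin{enumerate}
\item $\sum_{x\in\eta}u_t(x,\eta)=n_t(\eta)\le C$ almost surely;
\item $\int u_t\Phi\dd m\le C\la\Phi\ra$ for every $\Z^d$-stationary $\Phi\ge0$;
\item $\int u_t\1_{\{|x|>r\}}\dd m\le C(1+t)r^{-2}$ for every $r>0$;
\item $P_t(Hf)=HP_tf$ for bounded $\cT$-measurable $H$ and $f\in L^2(m)$.
\end{enumerate}
\end{lemma}

We will prove the two estimates below.

\begin{theorem}\label{t.Lp}
For each $p\ge2$, we have $\|u_t\|_p^p\le C\,t^{(1-p)\frac d2}$ for all $t>0$.
\end{theorem}

\begin{theorem}\label{t.L1}
If $\mu$ is ergodic, there is a positive definite matrix $D$, independent of $A$, such that $\|u_t-g_t\,\rho_\eta(A)/\rho\|_1\to0$ as $t\to\infty$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{t.main} and~\ref{t.llt} from Theorems~\ref{t.Lp} and~\ref{t.L1}]
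By translation invariance, the left side of \eqref{e.main} equals $\rho^{-1}\|P_t\1_Q\|_p^p$. This gives \eqref{e.main}. Likewise, \eqref{e.tv} is Theorem~\ref{t.L1} with $A=Q$, up to an error $O(t^{-1/2})$ from replacing $g_t(a-X)$ by $g_t(a)$.

For $p\ge1$, Jensen's inequality, symmetry and H\"older's inequality give
\begin{equation}\label{e.half}
\rho\la|P_sf|^p\ra\le\int(P_s\1_Q)|f|^p\dd m\le\|P_s\1_Q\|_{p+1}\|f\|_{p+1}^p .
\end{equation}
Taking $s=t/2$ and $f=P_s\1_{a+Q}$ yields \eqref{e.point}.

Now let $v^a_s=P_s\1_{a+A}-g_s(\cdot-a)\rho_\eta(a+A)/\rho$. Its norms do not depend on $a$. Interpolating between Theorems~\ref{t.Lp} and~\ref{t.L1}, we get $\|v_s^a\|_q=o(s^{-(1-1/q)d/2})$ for each $q<\infty$. By Lemma~\ref{l.basic}(4),
\[
P_{2s}\1_{a+A}=P_sv^a_s+\frac{\rho_\eta(a+A)}{\rho}\,s^{-\frac d2}P_s\psi,\qquad\psi:=s^{\frac d2}g_s(\cdot-a).
\]
By \eqref{e.half}, $\la|P_sv^a_s|^p\ra^{1/p}=o(s^{-d/2})$. The function $\psi$ is bounded and $Cs^{-1/2}$-Lipschitz. By \eqref{e.tv} and then Lemma~\ref{l.erg},
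\begin{align*}
P_s\psi&=\sum_{b\in\Z^d}\psi(b)g_s(b)\frac{\rho_\eta(b+Q)}\rho+o(1)\\
&=\frac1\rho\,\E\Big[\sum_{y\in\eta}\psi(y)g_s(y)\,\Big|\,\cT\Big]+o(1)=s^{\frac d2}g_{2s}(a)+o(1).
\end{align*}
The errors tend to $0$ in $\la|\cdot|\ra$, uniformly in $a$. They are bounded, so all their moments tend to $0$. This proves \eqref{e.llt}.
\end{proof}

\section{The exchange inequality}\label{s.exchange}

In this section $h$ is a large integer, and
\[
\BB=(-h^3,h^3)^d,\qquad R=\big\lceil h^{\frac1{2d}}\big\rceil,\qquad I_h(f)=\int\1_{\{x\in\BB\}}|\nabla f|^2\dd m .
\]
We write $U\preceq V$ if $U\le\exp(Ch^{1-1/(2d)})V$. Powers of $h$, as well as $\exp(CR^d\log R)$, $\exp(Ch^{2/3}\log h)$ and $\exp(Ch/R)$, are all $\preceq1$.

\begin{theorem}[Exchange inequality]\label{t.exchange}
For each $h\ge h_0(d,\kappa)$ there is an event $\cG_h$, with $\mu(\cG_h^c)\le3e^{-h}$, on which $\eta\cap B_{h^{2/3}/2}\ne\emptyset$, and such that for every $f\in\cD$,
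\[
\E\Big[\1_{\cG_h}\sum_{x,y\in\eta\cap B_{h^{2/3}}}\big(f(x,\eta)-f(y,\eta)\big)^2\Big]\preceq I_h(f).
\]
\end{theorem}

Write $y=(\bar y,y_d)\in\R^{d-1}\times\R$ and call $y_d$ the \emph{height} of $y$. We say that $y'$ is \emph{stacked on} $y$ if $|\bar y'-\bar y|<1$ and the \emph{gap}
\[
\gamma(y,y')=y'_d-y_d-\sqrt{1-|\bar y'-\bar y|^2}
\]
is positive. In that case $|y'-y|\le1+\gamma(y,y')$. Other spheres are allowed to lie between $y$ and $y'$.

Let $N_0\ge5$ bound the number of spheres in a vertical cylinder of radius $35$ and height $25$, and put $K=10N_0+10$. A \emph{$k$-chain} starting at $y_0$ is a sequence $(y_0,\dots,y_k)$, each point being stacked on the previous one, whose total gap is at most $K$. Its diameter is at most $k+K$. Deleting spheres from a configuration creates no chain.

Taking as coordinates the starting point, the horizontal increments and the gaps, we see that the set of $R$-chains starting in $\BB$ has Lebesgue measure at most
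\begin{equation}\label{e.chain}
|\BB|\,\frac{C^RK^R}{R!}\le\Big(\frac CR\Big)^{R+1}.
\end{equation}
Here we used that $|\BB|\le2^R$ for large $h$.

\subsection{Short jumps}

We first show that a sphere can jump to a nearby hole if there is no long chain above it.

\begin{lemma}\label{l.short}
Let $\mathcal S$ be the set of $(x,\omega,v,w)$ such that $x\in\omega\cap\BB$, $v\in\frac34\BB$, $|v-w|\le25$, the set $\omega+v+w$ is admissible, and none of its $10R$-chains starts in $B(v,2K)$ at a height $\ge\min(v_d,w_d)$. Then
\[
\int_{\mathcal S}\big(f(x,\omega+v)-f(x,\omega+w)\big)^2\dd v\dd w\dd m(x,\omega)\preceq I_h(f).
\]
\end{lemma}

\begin{proof}
It suffices to treat $v$ in a given unit cube. Let $\Lambda\subset\BB$ be the concentric open cube of side $C_1R$, with $C_1$ large. Condition on $\omega\setminus\Lambda$, on the number $N\le CR^d$ of spheres of $\omega$ in $\Lambda$, and on which sphere is tagged. Up to a factor $\kappa^{\pm N}$, we then integrate against a multiple of Lebesgue measure on the admissible positions in $\Lambda$ of these $N$ spheres and of $v,w$. Let $G=f(x,\omega+v)-f(x,\omega+w)$.

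Fix the horizontal coordinates of the $N+2$ spheres. For almost every choice, the admissible heights form a finite disjoint union of open convex subsets of $\R^{N+2}$, which we call \emph{fibres}. A fibre is specified by saying, for each pair of spheres at horizontal distance less than $1$, which one is stacked on the other.

Call a configuration \emph{roomy} if $v$ and $w$ can be joined by a curve in $\Lambda$ that stays at distance more than $3/2$ from $\omega$.

\smallskip
\emph{Step 1.} Let $T$ be the fibre of a point of $\mathcal S$. We construct $q\in\overline T$ in which $v$ and $w$ are joined by a curve in $\Lambda$ at distance at least $3$ from $\omega$.

Let $b=\min(v_d,w_d)$ and $\mathcal Z=\{y:|\bar y-\bar v|\le35\}$. Let $y_1,\dots,y_k$ be the spheres of $\omega+v+w$ in $\mathcal Z$ with height in $[b,b+25]$, listed by increasing height. They include $v$ and $w$, and $k\le N_0$. Set $\sigma(y_i)=10i$. Set $\sigma(y)=K$ for the spheres in $\mathcal Z$ with height in $(b+25,b+25+K]$. We call all these spheres \emph{seeds}; they lie in $B(v,2K)$.

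For any sphere $y$, consider the stacked sequences leading from a seed $y^*$ to $y$, including the trivial sequence if $y$ is a seed. Let $\delta(y)$ be the largest value of $\sigma(y^*)$ minus the total gap, or $0$ if no such value is positive. By the definition of $\mathcal S$, a sequence with positive value has fewer than $10R$ steps. Hence $0\le\delta\le K$, and $\delta$ vanishes outside $B(v,10R+3K)$. Moreover, $\delta(y')\ge\delta(y)-\gamma(y,y')$ whenever $y'$ is stacked on $y$. Raising every sphere $y$ by $\delta(y)$ therefore gives a point $q\in\overline T$, if $C_1$ is large enough.

Stacked sequences go strictly upwards. Thus $\delta=\sigma$ on seeds, and $\delta=0$ below height $b$. In $q$, the spheres $y_i$ have heights in $[b+10,b+15+K]$, and these heights differ pairwise by at least $10$. Every other sphere in $\mathcal Z$ has height below $b$ or above $b+25+K$. Take the segment between the new positions of $v$ and $w$. Whenever it crosses a ball $B(y_i,3)$ with $y_i\ne v,w$, replace the crossing by an arc on the boundary of that ball. This is possible since $d\ge2$, and it produces the desired curve.

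\smallskip
\emph{Step 2.} The homothety of centre $q$ and ratio $(2C_1R)^{-1}$ maps $T$ into $T$. At each point of its image, every sphere is within distance $1/2$ of its position in $q$, so this point is roomy. The roomy part $T'$ of $T$ thus satisfies $|T'|\ge(2C_1R)^{-N-2}|T|$. By Lemma~\ref{l.segment},
\[
\int_TG^2\le\frac{2|T|}{|T'|}\int_{T'}G^2+\frac2{|T'|}\int_T\int_T\big(G(\xi)-G(\xi')\big)^2\dd\xi\dd\xi'\preceq\int_{T'}G^2+\int_T|\nabla G|^2 .
\]
We sum this over the fibres that meet $\mathcal S$ and integrate over the remaining variables. By \eqref{e.insert}, the gradient terms contribute $\preceq I_h(f)$.

\smallskip
\emph{Step 3.} It remains to integrate $G^2$ over roomy configurations. Fix $(x,\omega)$ and let $F(v)=f(x,\omega+v)$. This function is in $H^1(U)$, where $U=\{v\in\Lambda:\operatorname{dist}(v,\omega)>1\}$. Tile $\Lambda$ by $O(R^d)$ equal cubes of diameter at most $1/2$. In a roomy configuration, $v$ and $w$ are linked by a self-avoiding sequence of adjacent cubes contained in $U$. Applying Lemma~\ref{l.segment} to the union of each two consecutive cubes, we obtain
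\[
\iint_{\text{roomy}}\big(F(v)-F(w)\big)^2\dd v\dd w\le R^C\int_U|\nabla F|^2 .
\]
Integrating in $m$ and using \eqref{e.insert} completes the proof.
\end{proof}

\subsection{Long jumps}

Untagged spheres are indistinguishable, so a long jump can be assembled from short jumps of different spheres.

\begin{lemma}\label{l.long}
Let $\mathcal L$ be the set of $(x,\xi,u,v)$ with the following properties:
\begin{itemize}
\item $x\in\xi\cap\BB$, $u\in\xi-x$, and $\xi+v$ is admissible;
\item $u,v\in\frac12\BB$ and $v_d\ge u_d+20$;
\item after deleting at most two suitable spheres from $\xi$, no $R$-chain starts at a height $>u_d$ within distance $h/4$ of the segment $[u,v]$.
\end{itemize}
Then the function
\[
\Psi(x,\xi):=\sum_{u\in\xi-x}\int\1_{\mathcal L}\,\big(f(x,\xi-u+v)-f(x,\xi)\big)^2\dd v
\]
satisfies $\int\Psi\dd m\preceq I_h(f)$.
\end{lemma}

\begin{proof}
Let $e_d$ be the vertical unit vector. Place equally spaced points on the segment from $u+6e_d$ to $v$, including its endpoints, with spacing in $[6,9]$. At each such point $a\ne v$ we choose a \emph{site} as follows.
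\begin{itemize}
\item If $x\in B(a,2)$, we choose nothing. This happens at most once.
\item Otherwise, if $B(a,2)$ contains a sphere of $\xi$, we choose the first such sphere in lexicographic order. This site is \emph{occupied}.
\item Otherwise we choose an independent uniform point of $B(a,1)$. This site is \emph{vacant}.
\end{itemize}
Adding the occupied site $u$ and the site $v$, we get a sequence $u=s_0,\dots,s_n=v$ with $n\le Ch^3$. All sites have height at least $u_d$, consecutive sites are within distance $25$, and $\xi\cup\{s_0,\dots,s_n\}$ is admissible.

Move the sphere on the last occupied site to $v$, one site at a time. Then move the sphere on the previous occupied site to the position just vacated, and so on, ending with the sphere at $u$. This transforms $\xi$ into $\xi-u+v$. For each $l<n$ there is exactly one jump from $s_l$ to $s_{l+1}$. Let $\omega_l$ be the configuration of the other spheres during that jump. It is obtained from $\xi$ by deleting one or two untagged spheres of $\BB$, and possibly adding $v$. By the Cauchy--Schwarz inequality,
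\[
\big(f(x,\xi-u+v)-f(x,\xi)\big)^2\le n\sum_{l<n}\big(f(x,\omega_l+s_l)-f(x,\omega_l+s_{l+1})\big)^2 .
\]

We check that $(x,\omega_l,s_l,s_{l+1})\in\mathcal S$. The set $\omega_l+s_l+s_{l+1}$ has at most three points outside $\xi$. Suppose that it has a $10R$-chain starting in $B(s_l,2K)$ at a height $\ge u_d$. Discard the first point of the chain, these three points, and the two exceptional spheres. What remains consists of at most six runs, and one of them has at least $(10R-5)/6\ge R+1$ points. This gives an $R$-chain forbidden by the definition of $\mathcal L$.

Finally, fix $l$. We claim that, after summing over $u$ and integrating over $v$, $(x,\xi)$ and the vacant sites, the measure induced on $(x,\omega_l,s_l,s_{l+1})$ is at most $h^C$ times the product of $m$ and Lebesgue measure. The sum over $u$ has at most $h^C$ terms. Each of $s_l,s_{l+1}$ is of one of three types:
\begin{itemize}
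\item one of the deleted spheres;
\item the point $v$, which is then not added to $\omega_l$;
\item a vacant site, whose conditional density is bounded.
\end{itemize}
In each of the finitely many cases, we bound the choice of the deleted spheres by the sum over all choices, and turn this sum into a Lebesgue integral by \eqref{e.insert}. If $v$ is added to $\omega_l$, we use \eqref{e.insert} in the other direction, turning the integral over $v$ into a sum over $\omega_l\cap\BB$. All variables left over range in $\BB$ and contribute a power of $h$. This proves the claim, and Lemma~\ref{l.short} concludes the proof.
\end{proof}

\subsection{Dismantling the chains}

\begin{proof}[Proof of Theorem~\ref{t.exchange}]
\emph{Step 1: the good event.} For integers $j\in[h,2h+1]$, let $\CC_j=[-jh,jh]^d$. Let $S=2K+10$. The \emph{$j$-th reservoir} is the row of $C_2h$ open cubes of side $S$ centred at the points
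\[
\big(iS,0,\dots,0,(j+\tfrac12)h\big),\qquad1\le i\le C_2h .
\]
We call these cubes \emph{cells}. Let $\cG_h$ be the event that:
\begin{enumerate}
\item[(a)] $\eta\cap B_{h^{2/3}/2}\ne\emptyset$;
\item[(b)] every family of disjoint $R$-chains of $\eta$ starting in $\BB$ has at most $h/(4R)$ members;
\item[(c)] for each $j\in[h,2h]$, at least $h$ cells of the $j$-th reservoir are empty.
\end{enumerate}
Condition (a) fails with probability at most $C\exp(-ch^{2d/3})\le e^{-h}$. By \eqref{e.gnz} and \eqref{e.chain}, condition (b) fails with probability at most $(C\kappa/R)^{h/4}\le e^{-h}$. By \eqref{e.empty}, the number of empty cells in a reservoir dominates a binomial variable with parameters $C_2h$ and $e^{-\kappa S^d}$. So (c) fails with probability at most $e^{-h}$ if the integer $C_2$ is large enough.

Assume that $\cG_h$ holds. Every $R$-chain starting in $\BB$ meets a member of a maximal disjoint family. Hence all these chains lie in a union of at most $h/(4R)$ balls of radius $2(R+K)$. Each such ball meets at most two of the shells $\CC_{j+1}\setminus\CC_j$. Let $j\in[h,2h]$ be the first index whose shell meets none of these chains. Then every $R$-chain starting in $\CC_{j+1}$ is contained in $\CC_j$.

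\smallskip
\emph{Step 2: the sequence of moves.} Let $x\ne y$ be spheres in $B_{h^{2/3}}$. We build a list $u_1,\dots,u_n$ of spheres in three stages, breaking ties lexicographically.
\begin{enumerate}
\item[(i)] As long as the unlisted spheres of $\eta-x-y$ contain an $R$-chain starting in $\CC_j$, select one whose starting point is highest, and append its $R+1$ spheres in order.
\item[(ii)] Append the unlisted spheres of $\eta-x-y$ within distance $1$ of the segment $[x,y]$. There are at most $Ch^{2/3}$ of them.
\item[(iii)] Append $y$.
\end{enumerate}
By (b), $n\le h$. Let $v_i$ be uniform in the unit cube centred in the $i$-th empty cell of the $j$-th reservoir, independently for different $i$. Set
\[
\xi_0=\eta,\qquad\xi_i=\xi_{i-1}-u_i+v_i .
\]
Each $v_i$ is at distance more than $K+1$ from all other spheres, so it belongs to no chain.

When a sphere of a selected chain is moved, the configuration without $x$ and $y$ has no $R$-chain starting in $\CC_{j+1}$ strictly above the starting point of the selected chain. During stages (ii) and (iii), it has no $R$-chain starting in $\CC_{j+1}$ at all. Also, the $h/4$-neighbourhood of $[u_i,v_i]$ is contained in $\CC_{j+1}$. Therefore
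\begin{equation}\label{e.inL}
(x,\xi_{i-1},u_i,v_i)\in\mathcal L\qquad\text{for all }1\le i\le n.
\end{equation}

Write $\xi_n=\omega+x$. The segment $[x,y]$ is at distance more than $1$ from $\omega$. Interchanging $x$ and $y$ changes only the last entry of the list, and leads to $\omega+y$ with the same $\omega$. Thus $f(x,\eta)-f(y,\eta)$ is the sum of
\begin{equation}\label{e.three}
f(x,\eta)-f(x,\omega+x),\qquad f(x,\omega+x)-f(y,\omega+y),\qquad f(y,\omega+y)-f(y,\eta).
\end{equation}

\smallskip
\emph{Step 3: the law of the intermediate configurations.} Let $\E$ also average over the points $v_i$. We claim that for every $i<h$ and every $\Phi\ge0$,
\begin{equation}\label{e.congestion}
\E\Big[\1_{\cG_h}\sum_{x\ne y\in\eta\cap B_{h^{2/3}}}\1_{\{i<n\}}\Phi(x,\xi_i)\Big]\preceq\int\Phi\dd m .
\end{equation}
On the event $i<n$, the sequence $(u_1,\dots,u_i)$ belongs to a deterministic set $\mathcal U_i\subset\BB^i$. This is the set of sequences made of some number of $R$-chains followed by at most $Ch^{2/3}$ arbitrary points; an incomplete chain is counted among the arbitrary points. By \eqref{e.chain},
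\[
|\mathcal U_i|\le h\,(C/R)^i\,(R|\BB|)^{Ch^{2/3}}\preceq(C/R)^i .
\]

The sum over $y$ and the choice of $j$ cost a power of $h$, so we fix $j$. The points $v_1,\dots,v_i$ lie in the $j$-th reservoir, are ordered by their first coordinate, and have joint conditional density at most $1$. Bound the choice of $(u_1,\dots,u_i)$ by the sum over all sequences of distinct untagged spheres that belong to $\mathcal U_i$. Applying \eqref{e.insert} $i$ times replaces this sum with a factor $\kappa^i|\mathcal U_i|$. Applying it $i$ more times, in the other direction, replaces the integral over $v_1,\dots,v_i$ with $\kappa^i$ times a sum over sets of $i$ spheres in the reservoir. The reservoir holds at most $C_3h$ spheres, for some integer $C_3$. The left side of \eqref{e.congestion} is therefore
\[
\preceq\binom{C_3h}{i}\Big(\frac{C\kappa^2}R\Big)^i\int\Phi\dd m\le\exp\Big(\frac{C_3C\kappa^2h}R\Big)\int\Phi\dd m,
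\]
which proves the claim.

\smallskip
\emph{Step 4: conclusion.} The first term in \eqref{e.three} is a sum of at most $h$ increments $f(x,\xi_i)-f(x,\xi_{i+1})$. By \eqref{e.inL}, the average over $v_{i+1}$ of the square of such an increment is at most $\Psi(x,\xi_i)$. By \eqref{e.congestion} and Lemma~\ref{l.long}, the first term contributes $\preceq I_h(f)$. The third term is symmetric.

For the second term, let $F_\omega(x)=f(x,\omega+x)$ and $U_\omega=\{x\in\BB:\operatorname{dist}(x,\omega)>1\}$. We have $\omega=\xi_{n-1}-x-y+v_n$. Apply \eqref{e.congestion} with $i=n-1$, summing over the possible values of $n$. Then use \eqref{e.gnz} to remove $x$ and $y$ and to add $v_n$. This shows that the contribution of the second term is
\[
\preceq\E\Big[\iint\1_{\{[x,y]\subset U_\eta\}}\big(F_\eta(x)-F_\eta(y)\big)^2\dd x\dd y\Big]\preceq\E\Big[\int_{U_\eta}|\nabla F_\eta|^2\Big]\preceq I_h(f),
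\]
where we used Lemma~\ref{l.segment} and then \eqref{e.gnz}.
\end{proof}

We now restate the result in terms of weights on the lattice. For $a\in\Z^d$, let $\pi(a)$ be the sphere closest to $a$, and set
\[
\osc_f(a)=\max\big\{|f(x,\eta)-f(y,\eta)|:\ x,y\in\eta\cap B(a,|\pi(a)-a|+2d)\big\}.
\]
The ball in this definition contains $a+Q$ and the points $\pi(a')$ for the neighbours $a'$ of $a$. Let $\Gamma(a,b)$ be the lattice path from $a$ to $b$ that adjusts the coordinates one after the other, endpoints included. Then
\begin{equation}\label{e.path}
|f(x,\eta)-f(y,\eta)|\le\sum_{c\in\Gamma(a,b)}\osc_f(c)
\end{equation}
whenever $x\in\eta\cap(a+Q)$, and either $y\in\eta\cap(b+Q)$ or $y=\pi(b)$.

\begin{corollary}\label{c.weight}
There is a stationary random field $(W(a))_{a\in\Z^d}$, with all moments bounded in terms of $d$ and $\kappa$, such that $W(a)\ge(1+|\pi(a)-a|)^{d+1}$ and
\[
\E\Big[\sum_{a\in\Z^d}\frac{\osc_f(a)^2}{W(a)}\Big]\le C\,\cE(f)\qquad\text{for all }f\in\cD.
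\]
\end{corollary}

\begin{proof}
Let $H(a)$ be the least $h\ge h_0$ such that the translate of $\cG_h$ by $a$ holds. Set $W(a)=\exp(C_4H(a)^{1-1/(2d)})$ with $C_4$ large. Since $\mu(H(a)>h)\le3e^{-h}$, all moments of $W(a)$ are finite. The lower bound on $W(a)$ follows from (a). On the event $H(a)=h$, the ball defining $\osc_f(a)$ is contained in $B(a,h^{2/3})$. By Theorem~\ref{t.exchange}, the expectation in the statement is at most
\[
\sum_{h\ge h_0}\exp\big((C-C_4)h^{1-\frac1{2d}}\big)\,Ch^{3d}\,\cE(f).\qedhere
\]
\end{proof}

\section{Proofs of the main results}\label{s.proofs}

\subsection{Nash inequality and heat kernel bound}

\begin{proposition}\label{p.nash}
Let $p\ge2$. For every $t\ge0$ such that $u_t\in\cD$, and every $\ell\in\{1,2,4,\dots\}$,
\[
\|u_t\|_p^p\le C\ell^2\,\cE(u_t^{p/2})+C\ell^{-d(p-1)}.
\]
\end{proposition}

\begin{proof}
Write $u=u_t$ and $f=u^{p/2}$. For an integer $s\ge1$, let $\square_s=\{0,\dots,s-1\}^d$. Let $\nu_s(c)$ be the fraction of $b\in\square_s$ such that $c\in\Gamma(0,b)$, so that $\sum_c\nu_s(c)\le ds$. Define
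\[
M_s(a)=s^{-d}\sum_{b\in a+\square_s}W(b)+s^{-1}\sum_c\nu_s(c-a)W(c).
\]
All moments of $M_s(a)$ are bounded uniformly in $s$. By the lower bound on $W$ and Lemma~\ref{l.basic}(1),
\[
\sum_{b\in\Z^d}\frac{u(\pi(b),\eta)}{W(b)}\le\sum_{y\in\eta}u(y,\eta)\sum_{b\in\Z^d}(1+|b-y|)^{-d-1}\le C .
\]
By the Cauchy--Schwarz inequality, the average of $u(\pi(b),\eta)^{1/2}$ over $b\in a+\square_s$ is at most $(CM_s(a)s^{-d})^{1/2}$. Hence at least half of these $b$ satisfy
\[
u(\pi(b),\eta)\le\tau:=4CM_s(a)s^{-d}.
\]

Let $x\in\eta\cap(a+Q)$. If $u(x,\eta)\ge2\tau$, then $f(x,\eta)-f(\pi(b),\eta)\ge\frac12f(x,\eta)$ for each such $b$. Averaging \eqref{e.path} over $b$ then gives $f(x,\eta)\le4\sum_c\nu_s(c-a)\osc_f(c)$. Whether or not $u(x,\eta)\ge2\tau$, we deduce that
\begin{equation}\label{e.pointwise}
u(x,\eta)^p\le u(x,\eta)\big(CM_s(a)s^{-d}\big)^{p-1}+16\,sM_s(a)\sum_c\nu_s(c-a)\frac{\osc_f(c)^2}{W(c)}.
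\end{equation}

Write $\ell=2^n$. Let $k(a)$ be the least $k\in\{0,\dots,n-1\}$ such that $M_{2^{n-k}}(a)\le2^k$, and let $k(a)=n$ if there is none. For every $q$, we have $\mu(k(a)>k)\le C_q2^{-kq}$, uniformly in $n$. If $k(a)<n$, we use \eqref{e.pointwise} with $s=2^{n-k(a)}$. If $k(a)=n$, we use $u^p\le u$.

For $x\in a+Q$, set $\Phi(x,\eta)=2^{k(a)(d+1)(p-1)}$. This function is $\Z^d$-stationary, and $\la\Phi\ra\le C$. Summing over $x$ and taking expectations, we obtain
\[
\|u\|_p^p\le C\ell^{-d(p-1)}\int u\,\Phi\dd m+C\sum_{k<n}2^k(\ell2^{-k})^2\,\E\Big[\sum_c\frac{\osc_f(c)^2}{W(c)}\Big].
\]
Lemma~\ref{l.basic}(2) and Corollary~\ref{c.weight} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.Lp}]
Let $N(t)=\|u_t\|_p^p$. For $t>0$, we have $u_t\in\cD$, and the chain rule gives $N'=-\frac{4(p-1)}p\cE(u_t^{p/2})$. Hence
\[
N\le-C_5\ell^2N'+C_5\ell^{-d(p-1)},
\]
and we may assume that $C_5\ge N(0)$. Choose the least dyadic $\ell$ for which the last term is at most $N/2$. Then $\ell\le CN^{-1/(d(p-1))}$, so that $N'\le-cN^{1+2/(d(p-1))}$. Integrating this inequality gives the result.
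\end{proof}

\subsection{Ergodicity}

\begin{proof}[Proof of Theorem~\ref{t.ergodic}]
By the spectral theorem, $P_t^0F$ converges to the projection of $F$ on $\{G:\cE^0(G)=0\}$. This space contains $L^2(\cT)$. By truncation, it suffices to show that a bounded $G$ with $\cE^0(G)=0$ is almost surely equal to a $\cT$-measurable function.

Set $f(x,\eta)=G(\eta-x)$. By \eqref{e.gnz}, the image of $m$ under $(x,\eta)\mapsto\eta-x$ is absolutely continuous with respect to $\mu$. Thus $f$ is well defined and $\nabla f=0$. Apply Theorem~\ref{t.exchange} to $\psi(x)f$, where $\psi\in C_c^\infty$ equals $1$ on $\BB$, and let $h\to\infty$. We find that, almost surely, $G(\eta-x)$ takes the same value $\widetilde G(\eta)$ for all $x\in\eta$.

Let $G'$ be a bounded function of the spheres in some bounded set, and let $\Lambda$ be a cube disjoint from that set. Then $G'(\eta-y)=G'(\eta)$ for $y\in\eta\cap\Lambda$. By \eqref{e.gnz},
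\[
\E|\widetilde G-G|\le2\|G\|_\infty\,\mu(\eta\cap\Lambda=\emptyset)+C|\Lambda|\,\E|G-G'| .
\]
Choose first the size of $\Lambda$, then $G'$ close to $G$, and then the position of $\Lambda$. This shows that $\widetilde G=G$ almost surely. By iteration, $G(\eta)=G(\eta\setminus B_r)$ almost surely for every $r$, as required.
\end{proof}

\subsection{Regularity in the position of the tagged sphere}

For the rest of this section, $\mu$ is ergodic and $t=\lambda^2$ with $\lambda\to\infty$. Fix $\eps\in(0,1)$. Theorem~\ref{t.Lp} and the spectral theorem give, for $s\in[\eps\lambda^2,\lambda^2]$,
\begin{equation}\label{e.apriori}
\|u_s\|_2+\lambda\|\nabla u_s\|_2+\lambda^2\|\partial_su_s\|_2\le C_\eps\lambda^{-\frac d2}.
\end{equation}

Take a non-negative $\beta\in C_c^\infty(\R^d)$ with $\sum_{j\in\Z^d}\beta(\cdot-j)=1$. For $\delta\in(0,1)$, define
\[
\beta_j(x)=\beta\Big(\frac x{\delta\lambda}-j\Big),\qquad c_j(s,\eta)=\frac1{\rho(\delta\lambda)^d}\sum_{y\in\eta}\beta_j(y)u_s(y,\eta).
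\]
By Lemma~\ref{l.basic}(1), $c_j\le C(\delta\lambda)^{-d}$. By Lemma~\ref{l.basic}(3), for $M\ge C$ and $\delta\lambda\ge1$,
\begin{equation}\label{e.tail}
\sum_{|j|>M/\delta}\int\beta_j\,(u_s+c_j)\dd m\le C\sum_{|j|>M/\delta}\int\beta_ju_s\dd m\le\frac C{M^2}.
\end{equation}

\begin{lemma}\label{l.reg}
We have
\[
\lim_{\delta\to0}\ \limsup_{\lambda\to\infty}\ \sup_{s\in[\eps\lambda^2,\lambda^2]}\Big\|u_s-\sum_j\beta_jc_j\Big\|_1=0 .
\]
\end{lemma}

\begin{proof}
Let $\bar N=\rho(\delta\lambda)^d$ and $N_j=\sum_{y\in\eta}\beta_j(y)$. Omitting $\eta$ from the notation, we have
\[
\sum_{x\in\eta}\beta_j(x)|u_s(x)-c_j|\le C\Big|1-\frac{N_j}{\bar N}\Big|+\frac1{\bar N}\sum_{x,y\in\eta}\beta_j(x)\beta_j(y)|u_s(x)-u_s(y)| .
\]
By Lemma~\ref{l.erg}, the first term tends to $0$ in $L^1(\mu)$. The support of $\beta_j$ lies in a lattice cube of side $C\delta\lambda$. Each vertex belongs to at most $C(\delta\lambda)^{d+1}$ of the paths $\Gamma(a,b)$ with endpoints in that cube. By \eqref{e.path}, the second term is at most $C\delta\lambda$ times the sum of $\osc_{u_s}$ over the cube.

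Sum the second term over $|j|\le M/\delta$. By Corollary~\ref{c.weight} and \eqref{e.apriori}, the expectation of this sum is at most
\[
C\delta\lambda\Big(\sum_{|c|\le CM\lambda}\E[W(c)]\Big)^{\frac12}\cE(u_s)^{\frac12}\le C_\eps\,\delta M^{\frac d2}.
\]
The other indices are handled by \eqref{e.tail}. We let $\lambda\to\infty$, then $\delta\to0$, and then $M\to\infty$.
\end{proof}

\subsection{Homogenization}

Consider the Hilbert space of stationary vector fields $\sigma(x,\eta)=(\sigma_y)_{y\in\eta}$, with $\sigma_y\in\R^d$ and squared norm $\la\sum_y|\sigma_y|^2\ra$. Let $e_i^*$ be the field equal to the basis vector $e_i$ at $y=x$, and to $0$ elsewhere. Let $\mathcal V$ be the set of bounded stationary functions $\chi$ such that $\psi(x)\chi\in\cD$ for all $\psi\in C_c^\infty$. Let $\sigma^i$ be the projection of $e_i^*$ on the orthogonal complement of $\{\nabla\chi:\chi\in\mathcal V\}$. We define
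\[
D_{ij}=\la\sigma^i\cdot\sigma^j\ra=\la\sigma^i\cdot e^*_j\ra .
\]

If $w\in\cD$ is bounded and vanishes for large $|x|$, then the integral $\chi$ of all its translates belongs to $\mathcal V$. Therefore
\begin{equation}\label{e.divfree}
\int\nabla w\cdot\sigma^i\dd m=\rho\,\la\nabla\chi\cdot\sigma^i\ra=0 .
\end{equation}
By a cutoff, this extends to products of a bounded element of $\cD$ with a Schwartz function of $x$.

Let $Z$ be a centred Gaussian vector with covariance $D$, which is possibly degenerate at this stage. We denote its expectation by $\mathrm E$.

\begin{proposition}\label{p.hom}
For every $\theta\in C_c^\infty(\R^d)$,
\[
\lim_{\lambda\to\infty}\E\Big|\sum_{x\in\eta}\theta(x/\lambda)\,u_{\lambda^2}(x,\eta)-\mathrm E[\theta(Z)]\,n_{\lambda^2}(\eta)\Big|=0 .
\]
\end{proposition}

\begin{proof}
We argue by duality. Let $G(\eta)$ satisfy $|G|\le1$. It may depend on $\lambda$, and all our estimates are uniform in $G$. For $s\le t=\lambda^2$, set
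\[
G_s=P^0_{t-s}G,\qquad\varphi_s(x)=\mathrm E\Big[\theta\Big(\frac{x+\sqrt{t-s}\,Z}\lambda\Big)\Big],\qquad J(s)=\int u_s\varphi_sG_s\dd m .
\]
Then $|G_s|\le1$ and $\int_0^t\cE^0(G_s)\dd s\le1$. The function $\varphi_s$ solves $\partial_s\varphi+\frac12\sum_{i,j}D_{ij}\partial_{ij}\varphi=0$. Its $k$-th derivatives in $x$ satisfy
\[
|\partial^k\varphi_s|\le C\lambda^{-k},\qquad\sum_{x\in\eta}|\partial^k\varphi_s(x)|^2\le C\lambda^{d-2k}.
\]
We must show that $J(t)-\mathrm E[\theta(Z)]\,\E[n_tG]\to0$.

By Lemma~\ref{l.basic}(1), $\int u_sG_s\dd m=\E[n_sG_s]=\E[n_tG]$. Splitting the integral at $|x|=\eps^{1/3}\lambda$ and using Lemma~\ref{l.basic}(3), we get, for large $\lambda$,
\[
\big|J(\eps t)-\mathrm E[\theta(Z)]\,\E[n_tG]\big|\le C\eps^{1/3}.
\]
It thus suffices to prove that $\int_{\eps t}^t|J'(s)|\dd s\to0$ for each fixed $\eps$.

We drop the subscript $s$. The function $\sum_{x\in\eta}u\varphi$ belongs to the domain of $\cE^0$, and $\cE^0(\sum_xu\varphi,G)=\frac12\int\nabla(u\varphi)\cdot\nabla G\dd m$. Hence
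\begin{align*}
J'&=\int uG\,\partial_s\varphi\dd m-\frac12\int\nabla u\cdot\nabla(\varphi G)\dd m+\frac12\int\nabla(u\varphi)\cdot\nabla G\dd m\\
&=\int uG\,\partial_s\varphi\dd m-\frac12\sum_i\int\partial_i\varphi\,\big(G\nabla u-u\nabla G\big)\cdot e_i^*\dd m .
\end{align*}
Given $\alpha>0$, write $e_i^*=\sigma^i+\nabla\chi^i+r^i$ with $\chi^i\in\mathcal V$ and $\la|r^i|^2\ra\le\alpha^2$. Insert this decomposition in the term containing $\nabla u$, and apply \eqref{e.divfree} to $w=uG\,\partial_i\varphi$. With summation over $i$ and $j$, we find that $2J'=T_1+T_2-T_3-T_4$, where
\begin{align*}
T_1&=\int uG\,(\sigma^i\cdot e_j^*-D_{ij})\,\partial_{ij}\varphi\dd m,&T_2&=\int u\,\partial_i\varphi\,(\sigma^i+e_i^*)\cdot\nabla G\dd m,\\
T_3&=\int G\,\partial_i\varphi\,\nabla u\cdot\nabla\chi^i\dd m,&T_4&=\int G\,\partial_i\varphi\,\nabla u\cdot r^i\dd m .
\end{align*}

\emph{The term $T_1$.} We show that $\lambda^2T_1\to0$ uniformly in $s\in[\eps t,t]$. By Lemma~\ref{l.basic}(2), at the price of an arbitrarily small error, we may replace $\sigma^i\cdot e_j^*-D_{ij}$ with a bounded stationary function $\Phi$ such that $\la\Phi\ra=0$. By Lemma~\ref{l.reg} and \eqref{e.tail}, we may then replace $u$ with $\sum_{|k|\le M/\delta}\beta_kc_k$. Since $c_kG$ does not depend on $x$ and is bounded by $C(\delta\lambda)^{-d}$, we are left with finitely many terms of the form
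\[
C(\delta\lambda)^{-d}\,\E\Big|\sum_{x\in\eta}\beta_k(x)\,\lambda^2\partial_{ij}\varphi(x)\,\Phi(x,\eta)\Big| .
\]
Each of them tends to $0$ by Lemma~\ref{l.erg}.

\emph{The term $T_2$.} For $\sigma=\sigma^i+e_i^*$, the corresponding summand is at most
\[
C\lambda^{-1}\cE^0(G)^{\frac12}\,\Sigma^{\frac12},\qquad\Sigma:=\E\Big[\sum_{y\in\eta}\Big(\sum_{x\in\eta}u(x,\eta)|\sigma_y(x,\eta)|\Big)^2\Big].
\]
Write $\sigma=\sigma'+\sigma''$, where $\sigma'_y=\sigma_y\1_{\{|y-x|\le L,\ |\sigma_y|\le L\}}$. The contribution of $\sigma'$ to $\Sigma$ is at most $C_L\|u\|_2^2$, which tends to $0$. By the Cauchy--Schwarz inequality and Lemma~\ref{l.basic}(1)--(2), the contribution of $\sigma''$ is at most
\[
C\int u\,|\sigma''|^2\dd m\le C\la|\sigma''|^2\ra,
\]
which is small for large $L$. So $\Sigma\to0$ uniformly in $s$. Since $\int_0^t\cE^0(G_s)^{1/2}\dd s\le\lambda$, we conclude that $\int_{\eps t}^t|T_2|\dd s\to0$.

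\emph{The term $T_3$.} Using the equation for $u$, we write
\[
T_3=-2\int\partial_su\,\chi^iG\,\partial_i\varphi\dd m-\int\chi^i\,\nabla u\cdot\nabla(G\,\partial_i\varphi)\dd m .
\]
By \eqref{e.apriori}, $|T_3|\le C_{\eps,\alpha}(\lambda^{-3}+\lambda^{-2}\cE^0(G)^{1/2})$. Its time integral is $O(\lambda^{-1})$.

\emph{The term $T_4$.} By \eqref{e.apriori} and the stationarity of $r^i$, we have $|T_4|\le C_\eps\alpha\lambda^{-2}$. Its time integral is at most $C_\eps\alpha$. Since $\alpha$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{t.L1}]
Apply Proposition~\ref{p.hom} with $A=Q$ and take expectations. By Theorem~\ref{t.Lp},
\[
\rho\,|\mathrm E[\theta(Z)]|\le\limsup_{\lambda\to\infty}\|u_{\lambda^2}\|_2\,\|\theta(\cdot/\lambda)\|_2\le C\|\theta\|_{L^2(\R^d)} .
\]
Hence $Z$ has a density, and $D$ is positive definite.

Let $A$ be general, and fix $\delta$ and $j$. Proposition~\ref{p.hom} with $\theta=\beta(\cdot/\delta-j)$ shows that
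\[
(\delta\lambda)^d\,c_j(t,\eta)-\frac{n_t}\rho\int\beta_jg_t\longrightarrow0\qquad\text{in }L^1(\mu).
\]
Moreover, $n_t\to\rho_\eta(A)$ in $L^1(\mu)$ by Theorem~\ref{t.ergodic}. Recall that $\sum_{x\in\eta}\beta_j(x)\le C(\delta\lambda)^d$. Using \eqref{e.tail} for large $j$, we deduce that
\[
\Big\|\sum_j\beta_jc_j-\frac{\rho_\eta(A)}\rho\sum_j\beta_j\,(\delta\lambda)^{-d}\!\int\beta_jg_t\Big\|_1\longrightarrow0 .
\]
The last sum over $j$ differs from $g_t$ by at most $C\delta$ in $L^1(m)$. We conclude by Lemma~\ref{l.reg}, letting $\delta\to0$.
\end{proof}

\appendix

\section{Technical lemmas}

\begin{lemma}\label{l.segment}
Let $T\subset\R^n$ be bounded and convex, let $U\subset T$ be open, and let $F\in H^1(U)$. Then
\[
\iint\1_{\{[a,b]\subset U\}}\big(F(a)-F(b)\big)^2\dd a\dd b\le2^n(\operatorname{diam}T)^2\,|T|\int_U|\nabla F|^2 .
\]
\end{lemma}

\begin{proof}
By density and Fatou's lemma, we may assume that $F$ is smooth in $U$. The integrand is then at most $(\operatorname{diam}T)^2\int_0^1|\nabla F|^2(a+s(b-a))\dd s$. For $s\le1/2$, fix $b$ and change the variable $a$ to $a+s(b-a)$; the Jacobian is at least $2^{-n}$. For $s\ge1/2$, interchange the roles of $a$ and $b$.
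\end{proof}

\begin{lemma}\label{l.erg}
Let $\mu$ be ergodic, and let $\Phi$ be bounded and stationary. There is a function $\epsilon(\lambda)$, tending to $0$ as $\lambda\to\infty$, such that for every $w\in C^1(\R^d)$,
\[
\E\Big|\sum_{x\in\eta}w(x)\Phi(x,\eta)-\rho\la\Phi\ra\int w\Big|\le\epsilon(\lambda)\big(\|w\|_{L^1(\R^d)}+\lambda\|\nabla w\|_{L^1(\R^d)}\big).
\]
\end{lemma}

\begin{proof}
Replace $w$ with its convolution with $|B_r|^{-1}\1_{B_r}$. This changes the left side by at most $Cr\|\nabla w\|_{L^1}$. After the replacement, the left side is at most
\[
\|w\|_{L^1}\,\E\Big||B_r|^{-1}\sum_{x\in\eta\cap B_r}\Phi(x,\eta)-\rho\la\Phi\ra\Big| .
\]
The expectation tends to $0$ as $r\to\infty$, by the mean ergodic theorem. Take $r=\sqrt\lambda$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.basic}]
Statement (4) holds for $P^\Lambda_t$, since $H$ depends only on $\eta\setminus\Lambda$. It passes to the limit.

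For (2), we may assume that $A=Q$, by covering $A$ with finitely many unit cubes. Then
\[
\int u_t\Phi\dd m=\sum_{a\in\Z^d}\int\1_Q\,\Phi\,P_t\1_{a+Q}\dd m\le\rho\la\Phi\ra .
\]

For (3), note that $(A',A)\mapsto\int\1_{A'}P_t\1_A\dd m$ defines a measure on $\R^d\times\R^d$. It is invariant under diagonal translations, and its first marginal is at most $\rho\dd x$. Hence there is a sub-probability measure $k_t$ such that
\[
\int\psi'\,P_t\psi\dd m=\rho\iint\psi'(x)\psi(x+a)\,k_t(\mathrm da)\dd x .
\]
Take $\psi=\psi_0(\cdot/r)$, where $\psi_0\ne0$ is smooth, non-negative and supported in $B_1$. By the spectral theorem,
\[
\big(1-k_t(B_{2r})\big)\|\psi\|_2^2\le\int\psi\,(\psi-P_t\psi)\dd m\le t\,\cE(\psi)\le\frac{Ct}{r^2}\|\psi\|_2^2 .
\]
So $k_t$ is a probability measure and $k_t(B_{2r}^c)\le Ctr^{-2}$. This gives (3), and also $\int u_t\dd m=\rho|A|$.

The identity in (1) holds in finite volume, by linearity. Letting $\Lambda\uparrow\R^d$ along a subsequence, Fatou's lemma gives $\sum_xu_t(x,\eta)\le n_t(\eta)\le\|n_0\|_\infty$. The first two quantities both have expectation $\rho|A|$, so they are equal almost surely.
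\end{proof}

\end{document}
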